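# On the Payne–Pólya–Weinberger inequality for spherical domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the spherical version of the Payne–Pólya–Weinberger conjecture for consecutive Dirichlet eigenvalues on all open subsets $\Omega$ of the two-sphere that contain no pair of antipodal points, and thus on all subdomains of a hemisphere: for every $m$, the eigenvalue $\lambda_{m+1}(\Omega)$ is at most the second eigenvalue of the spherical cap whose first eigenvalue is $\lambda_m(\Omega)$. The bound is attained for every $m$. It extends a theorem of Ashbaugh and Benguria from $m=1$ to all indices, and contains the recently established planar inequality as a scaling limit. On arbitrary open subsets of the sphere we obtain the same bound for $m=2,3$ and for all $m\ge 65$.

## 1. Introduction

An inequality between the Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\dots$ of a domain is called *universal* if the domain enters it only through these eigenvalues.

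The oldest example is due to Payne, Pólya and Weinberger [9], who showed that $\lambda_{m+1}\le3\lambda_m$ on every bounded planar domain. They conjectured that $3$ may be replaced by $j_1^2/j_0^2\approx2.539$, the value of $\lambda_2/\lambda_1$ on a disc. Here $j_\ell$ is the first positive zero of the Bessel function $J_\ell$. We refer to [1] for the history of the problem.

Ashbaugh and Benguria settled the case $m=1$ in all dimensions [2], and reached $m=2,3$ by passing to nodal domains [3]. The case $m=4$ was obtained only recently, by Song and Zhang [11] and by Shi [10]. Huang, Song, Zhou and Zou [8] then proved the planar conjecture for all $m$.

Less is known in curved spaces. For domains in a hemisphere, Ashbaugh and Benguria [4] proved that $\lambda_2$ is at most the second eigenvalue of the cap with the same first eigenvalue; the hyperbolic analogue is due to Benguria and Linde [5]. For general $m$, the universal inequality of Cheng and Yang [6] yields $\lambda_{m+1}\le3\lambda_m+2$ on $\mathbb S^2$. We are not aware of a sharp bound on the sphere that is valid for all indices, and the purpose of this note is to provide one.

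Our argument has three ingredients:

(a) a multiplier $G$ built from the first two eigenfunctions of a cap, which we take from [2, 4];

(b) a topological choice of the centre of $G$, for which some complex combination $\Psi$ of the first $m$ eigenfunctions gives an admissible trial function $G\Psi$;

(c) a sharp bound on the energy of $G\Psi$.

The difficulty lies in (c), because the real and imaginary parts of $\Psi$ interact through the phase of $G$. In the plane, [8] relies on an inequality for a pair of functions, proved by angular Fourier decomposition, and we follow this general scheme.

Two new obstacles appear on the sphere. First, there is no scaling, so the estimates must be uniform over a whole family of Legendre functions. Second, $G$ vanishes at two antipodal points, and each is the centre of an extremal cap. Each cap imposes a condition on the phase of $\Psi$, but only one phase is at our disposal. We meet this in two ways: by folding the sphere onto a hemisphere, and by using the spectral gap itself to decouple the two caps.

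The paper is organised as follows. In Section 2 we fix notation and introduce $G$. Our first main result, Theorem 3.2, gives the sharp inequality for all $m$ on sets without antipodal points. We deduce it in Section 3 from four lemmata, which are proved in Subsection 3.1. In Section 4 we drop all assumptions on the set. Our second main result, Theorem 4.1, covers all but finitely many indices; the remaining ones are left open. Appendices A and B contain the estimates on the eigenfunctions of a cap.

## 2. General setting

Let $\Omega$ be a nonempty open subset of the unit sphere $\mathbb S^2\subset\mathbb R^3$. We regard $H^1_0(\Omega)$ as a subspace of $H^1(\mathbb S^2)$. We denote by $\lambda_1\le\lambda_2\le\dots$ the Dirichlet eigenvalues of $\Omega$, by $u_1,u_2,\dots$ real orthonormal eigenfunctions, and by $E_m$ the complex span of $u_1,\dots,u_m$. For $\mu\in\mathbb R$ put
$$q_\mu(\Psi)=\int_{\mathbb S^2}\big(|\nabla\Psi|^2-\mu|\Psi|^2\big).$$

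Given $z\in\mathbb S^2$, let $(r,\theta)$ be geodesic polar coordinates about $z$, and write $s=\sin r$ and $c=\cos r$. Let $N=\{r<\pi/2\}$, and let $q^N_\mu$ be the same form with the integral taken over $N$.

For each $\lambda\ge2$ there is a unique $a\in(0,\pi/2]$ such that the cap $B_a=\{r<a\}$ has first eigenvalue $\lambda$. We set
$$\Lambda=\Phi(\lambda):=\lambda_2(B_a),\qquad \gamma=\Lambda-\lambda,\qquad \varepsilon=\tfrac65 .$$
The corresponding eigenfunctions are $U(r)$ and $V(r)e^{\pm i\theta}$, with $U,V>0$ on $(0,a)$. Indeed, the derivative of the second radial eigenfunction solves the equation with angular number one and vanishes before $r=a$, so the second eigenvalue is not radial.

**Lemma 2.1.** *For all $\lambda\ge2$,*
$$\frac{j_0^2}{a^2}-\frac25\le\lambda\le\frac{j_0^2}{a^2}-\frac13,\qquad \frac{j_1^2}{a^2}\le\Lambda\le\frac{j_1^2}{a^2}+\frac15. \tag{2.1}$$
*Consequently*
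$$\gamma\ge\tfrac32\lambda,\qquad \gamma-\varepsilon\lambda\ge\tfrac13\lambda,\qquad\gamma\sin^2a>1. \tag{2.2}$$
*If $\lambda\ge12$, then also*
$$\gamma\sin^2a\ge7.5,\qquad(\gamma-\varepsilon\lambda)\sin^2a\ge1.65,\qquad \lambda s^2\le5.79\le8c\ \text{ on }B_a. \tag{2.3}$$

*Proof.* Substitute $\sqrt{r/s}\,F(r)e^{i\ell\theta}$ into the Rayleigh quotient of $B_a$. This gives the Rayleigh quotient of $Fe^{i\ell\theta}$ on the Euclidean disc of radius $a$, with the additional potential $(\ell^2-\frac14)(s^{-2}-r^{-2})-\frac14$. Since $\frac13\le s^{-2}-r^{-2}<\frac35$ on $(0,\pi/2]$, we obtain (2.1).

As $j_0^2<5.79$ and $j_1^2>14.68$, it follows that
$$\lambda a^2<5.79,\qquad\gamma a^2>8.89,\qquad(\gamma-\varepsilon\lambda)a^2>1.942,$$
whence (2.2). For $\lambda=12$ we have $U=5c^3-3c$ and $\sin^2a=\frac25$. Thus $\lambda\ge12$ implies $\cos a\ge\sqrt{3/5}$, $a<0.685$ and $\sin^2a\ge0.85\,a^2$, which gives (2.3). ∎

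We shall mostly use the conformal coordinate $t=\log\tan(r/2)$, and write $t_a$ for its value at $r=a$. Then $s_t=sc$ and $c_t=-s^2$, the area element is $s^2\,dt\,d\theta$, and
$$U_{tt}=-\lambda s^2U,\qquad V_{tt}=(1-\Lambda s^2)V .$$
Normalise $V$ so that $g:=V/U$ equals $1$ at $t_a$. We have
$$(U^2g_t)_t=(1-\gamma s^2)U^2g. \tag{2.4}$$
The function $U^2g_t=UV_t-U_tV$ vanishes at $t_a$, and by (2.4) it does so to third order. Hence $g_t(t_a)=0$.

Extend $g$ by $g=1$ for $a\le r\le\pi/2$, and then by $g(\pi-r)=g(r)$. Following [4], define
$$G=G_z=g(r)e^{i\theta}.$$
This function is Lipschitz on $\mathbb S^2$, vanishes only at $\pm z$, and satisfies $G(-x)=-G(x)$.

Finally, $\psi:=-U_t/s$ is positive on $(-\infty,t_a]$ and solves $\psi_{tt}=(1-\lambda s^2)\psi$. On $(-\infty,t_a)$ we put
$$p=-\frac{U_t}U,\qquad\sigma=\frac{g_t}g,\qquad\tau=p+\frac{\psi_t}\psi,\qquad\xi=g^{-2}-1 .$$
Note that
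$$p_t=p^2+\lambda s^2,\qquad \frac{\psi_t}{\psi}=\frac{\lambda s^2}p-c. \tag{2.5}$$
Proposition A.1 shows that $\tau>0$ and $\sigma\tau\ge1$. In particular $g$ is increasing on the cap, so $0\le g\le1$ everywhere, as is known from [4].

## 3. The Payne–Pólya–Weinberger inequality for sets without antipodal points

Our first main result concerns the following class of sets, which contains all open subsets of a hemisphere.

**Assumption 3.1.** $\Omega\subset\mathbb S^2$ is nonempty and open, and $\Omega\cap(-\Omega)=\emptyset$.

Under this assumption, $f\mapsto f-f(-\,\cdot)$ maps $H^1_0(\Omega)$ into the odd functions on $\mathbb S^2$ and preserves the Rayleigh quotient. The odd spectrum of the sphere begins with $2,2,2,12$, so
$$\lambda_1\ge2,\qquad\lambda_4\ge12. \tag{3.1}$$

**Theorem 3.2.** *Under Assumption 3.1, for every $m\in\mathbb N$,*
$$\lambda_{m+1}(\Omega)\le\Phi(\lambda_m(\Omega)). \tag{3.2}$$

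The bound is sharp for every $m$: a union of $m$ disjoint congruent caps in a hemisphere gives equality. The theorem also yields the conjecture in its traditional form, as a bound on ratios.

**Proposition 3.3.** *Under Assumption 3.1, let $\Omega^\star$ be a cap with the same area as $\Omega$. Then for every $m\in\mathbb N$,*
$$\frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}\le\frac{\lambda_2(\Omega^\star)}{\lambda_1(\Omega^\star)}\le3\qquad\text{and}\qquad\lambda_{m+1}(\Omega)\le\frac{j_1^2}{j_0^2}\,\lambda_m(\Omega)+1.22 .$$

Applying the last inequality to the image of a shrinking planar domain under the exponential map, we recover the planar theorem of [8].

The proofs rest on four lemmata, none of which requires Assumption 3.1. They are proved in Subsection 3.1.

**Lemma 3.4** (Choice of the centre). *Let $\lambda\ge2$ and $m\in\mathbb N$. There exist $z\in\mathbb S^2$ and $0\ne\Psi\in E_m$ such that $G_z\Psi$ is orthogonal to $E_m$.*

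For any such pair, $G\Psi$ is a nonzero element of $H^1_0(\Omega)$. The variational principle therefore gives
$$q_\Lambda(G\Psi)\le0\quad\Longrightarrow\quad\lambda_{m+1}\le\Lambda. \tag{3.3}$$

**Lemma 3.5** (One function). *Let $\lambda\ge2$. Then $q^N_\Lambda(Gf)\le q^N_\lambda(f)$ for all real $f\in H^1(N)$.*

**Lemma 3.6** (Low indices). *For every nonempty open $\Omega\subset\mathbb S^2$, we have $\lambda_2\le\Phi(\lambda)$ whenever $\lambda\ge\max\{2,\lambda_1\}$, and $\lambda_4\le\Phi(\lambda)$ whenever $\lambda\ge\lambda_2$.*

The last lemma is the central estimate. It contains a remainder term that is only needed in Section 4. Put $T=\{\pi/6\le r\le5\pi/6\}$, and let $\kappa=\frac\lambda3-6.6$ if $\lambda\ge72$ and $\kappa=0$ otherwise.

**Lemma 3.7** (Two functions). *Let $\lambda\ge12$, and let $\Psi=f+ih\in H^1(N)$ with $f,h$ real and $\int_0^{2\pi}h(a,\theta)\,d\theta=0$. Then*
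$$q^N_\Lambda(G\Psi)\le q^N_\lambda(\Psi)+\varepsilon\,q^N_\lambda(h)-\kappa\int_{T\cap N}|\Psi|^2. \tag{3.4}$$

By reflection in the equator, Lemmata 3.5 and 3.7 also hold on the opposite hemisphere, with the circle $r=\pi-a$ in place of $r=a$.

*Proof of Theorem 3.2.* For $m\le3$ the claim follows from Lemma 3.6 and (3.1). Let $m\ge4$ and $\lambda=\lambda_m\ge12$, and take $z$ and $\Psi$ from Lemma 3.4. We fold $\Psi$ onto $N$ by setting
$$\Psi^\flat(x)=\Psi(x)+\Psi(-x),\qquad x\in N .$$
After multiplying $\Psi$ by a unimodular constant, we may assume that the mean of $\Psi^\flat$ over the circle $r=a$ is real.

The two summands and their gradients vanish almost everywhere outside the disjoint sets $\Omega$ and $-\Omega$, respectively. Since $G$ is odd, it follows that
$$q^N_\Lambda(G\Psi^\flat)=q_\Lambda(G\Psi),\qquad q_\lambda^N(\Psi^\flat)=q_\lambda(\Psi),\qquad q^N_\lambda(\operatorname{Im}\Psi^\flat)=q_\lambda(\operatorname{Im}\Psi).$$
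Both $\Psi$ and $\operatorname{Im}\Psi$ belong to $E_m$, on which $q_\lambda\le0$. Lemma 3.7 thus yields $q_\Lambda(G\Psi)\le0$, and (3.3) completes the proof. ∎

*Proof of Proposition 3.3.* By (2.1), $\Phi(\lambda)\le(j_1^2/j_0^2)(\lambda+\frac25)+\frac15$, which gives the second assertion.

For the first, note that $\Omega^\star$ is no larger than a hemisphere. The spherical Faber–Krahn inequality [12] gives $\lambda_m(\Omega)\ge\lambda_1(\Omega^\star)$, so the cap with first eigenvalue $\lambda_m(\Omega)$ is no larger than $\Omega^\star$. It is proved in [4] that $\lambda_2(B_a)/\lambda_1(B_a)$ increases with $a\in(0,\pi/2]$, and its value at $\pi/2$ is $3$. The claim now follows from (3.2). ∎

### 3.1. Proofs of the lemmata

*Proof of Lemma 3.4.* Regard $T_z\mathbb S^2$ as a complex line. Intrinsically,
$$G_z(x)=\frac{g(r)}{\sin r}\,\big(x-(x\cdot z)z\big)\in T_z\mathbb S^2,$$
and this depends continuously on $(z,x)$. The $m\times m$ matrix with entries $\int G_zu_iu_k$ thus has its entries in $T_z\mathbb S^2$. Its determinant is a continuous section of the complex line bundle $(T\mathbb S^2)^{\otimes m}$. This bundle has degree $2m\ne0$, so the determinant vanishes at some $z$. A nonzero vector in the kernel provides $\Psi$. ∎

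The proofs of Lemmata 3.5 and 3.7 start from the same computation. By density, it suffices to consider functions that are smooth on $\overline N$; the condition on the mean of $h$ can be preserved by subtracting constants.

Put $w=1-g^2$. For real $f$ we use
$$(gf)_t^2=g^2f_t^2+(gg_tf^2)_t-gg_{tt}f^2 .$$
Since $g_t$ is continuous and vanishes at $t=0$ and $t=-\infty$, this gives
$$q^N_\lambda(f)-q^N_\Lambda(Gf)=\iint\Big[w\,(f_t^2+f_\theta^2-\lambda s^2f^2)+\big(gg_{tt}+(\gamma s^2-1)g^2\big)f^2\Big]\,dt\,d\theta .$$
By (2.4), the last coefficient equals $2p\sigma g^2$ on the cap. Expanding $f$ in the real orthonormal Fourier basis in $\theta$, we find that a coefficient $\varphi(t)$ of order $\ell$ contributes
$$R_\ell(\varphi)=\int_{-\infty}^{t_a}\Big[w\big(\varphi_t^2+(\ell^2-\lambda s^2)\varphi^2\big)+2p\sigma g^2\varphi^2\Big]dt+\int_{t_a}^0(\gamma s^2-1)\varphi^2\,dt. \tag{3.5}$$
Its contribution to $q^N_\lambda(f)$ is
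$$Q_\ell(\varphi)=\int_{-\infty}^0\big(\varphi_t^2+(\ell^2-\lambda s^2)\varphi^2\big)\,dt .$$

To bound $R_\ell$ from below we use the functions
$$b_0=-p,\qquad b_1=\frac{\psi_t}\psi,\qquad b_2=2-\frac{\lambda s^2}4 .$$
On the cap they satisfy $(b_k)_t+b_k^2\le k^2-\lambda s^2$. For $k=0,1$ this holds with equality. For $k=2$ it is equivalent to $\lambda s^2\le8c$, and so holds for $\lambda\ge12$ by (2.3).

Now integrate $w\varphi_t^2\ge wb_k(\varphi^2)_t-wb_k^2\varphi^2$ by parts, using $w_t=-2\sigma g^2$ and $w=\xi g^2$. For $\ell\ge k$ we obtain
$$R_\ell(\varphi)\ge\int_{-\infty}^{t_a}\big[2\sigma(p+b_k)+(\ell^2-k^2)\xi\big]g^2\varphi^2\,dt+\int_{t_a}^0(\gamma s^2-1)\varphi^2\,dt. \tag{3.6}$$
There is no boundary term at $t_a$, since $w$ vanishes there to second order and $b_k$ has at most a simple pole. There is none at $-\infty$ either, since there $b_0\to0$, while $\varphi\to0$ if $\ell\ge1$.

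*Proof of Lemma 3.5.* By (3.6) with $k=0$ and by (2.2), $R_\ell\ge0$ for every $\ell$. ∎

*Proof of Lemma 3.6.* Let $\lambda\ge\max\{2,\lambda_1\}$. Lemma 3.4 with $m=1$ gives a centre for which $Gu_1\perp u_1$. Applying Lemma 3.5 on both hemispheres yields $q_\Lambda(Gu_1)\le q_\lambda(u_1)\le0$, and so $\lambda_2\le\Lambda$.

For the second assertion we use the nodal domain argument of [3]. Let $\lambda\ge\lambda_2$; then $\lambda\ge\lambda_2(\mathbb S^2)=2$. There are disjoint open sets $\Omega',\Omega''\subset\Omega$ whose first eigenvalues are at most $\lambda$. Indeed, if $u_1$ or $u_2$ changes sign, take its positivity and negativity sets. Otherwise take $\{u_1\ne0\}$ and $\{u_2\ne0\}$, which are disjoint by orthogonality. Each of the two sets has two eigenvalues not exceeding $\Phi(\lambda)$, whence $\lambda_4\le\Phi(\lambda)$. ∎

*Proof of Lemma 3.7.* Since $|\partial_\theta(e^{i\theta}\Psi)|^2=(f_\theta-h)^2+(h_\theta+f)^2$, we have
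$$q^N_\Lambda(G\Psi)=q^N_\Lambda(Gf)+q^N_\Lambda(Gh)+4\iint g^2fh_\theta\,dt\,d\theta .$$
The last term pairs the cosine coefficient of $f$ of order $\ell$ with the sine coefficient of $h$ of the same order, and vice versa. It therefore suffices to prove that
$$R_\ell(\varphi)+R_\ell(\chi)+\varepsilon Q_\ell(\chi)\ \ge\ 4\ell\int g^2|\varphi\chi|\,dt+\kappa\int_Ts^2(\varphi^2+\chi^2)\,dt \tag{3.7}$$
for all $\ell\geq0$ and all coefficients $\varphi,\chi$ of order $\ell$, where $\chi(t_a)=0$ if $\ell=0$.

On $[t_a,0]$ put $X=\gamma s^2-1-\kappa s^2\mathbf 1_T$. We claim that
$$X\ge6.5\qquad\text{and}\qquad X\ge\varepsilon\lambda s^2+0.65\qquad\text{on }[t_a,0]. \tag{3.8}$$
Where $\kappa\mathbf 1_T=0$, this follows from (2.3). If $\lambda\ge72$, then $a<\pi/6$ by (2.1), so $T$ does not meet the cap. On $T$ we have $s^2\ge\frac14$, and $\gamma-\varepsilon\lambda-\kappa\ge6.6$ by (2.2). This gives the second inequality in (3.8), and the first follows from it since $\varepsilon\lambda s^2>21$ there.

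Suppose first that $\ell=0$. The integrals over the cap in $R_0(\varphi)$ and $R_0(\chi)$ are nonnegative by (3.6) with $k=0$. So is the one in $Q_0(\chi)$, because $\chi(t_a)=0$ and $\lambda=\lambda_1(B_a)$. What remains of (3.7) is bounded below by $\int_{t_a}^0\big[X\varphi^2+(X-\varepsilon\lambda s^2)\chi^2\big]dt\ge0$.

Now let $\ell\ge1$. We define $X$ on the cap by
$$X=2\sigma\tau\quad\text{if }\ell=1,\qquad X=2\sigma(p+b_2)+(\ell^2-4)\xi\quad\text{if }\ell\ge2 .$$
By Propositions A.1 and B.1, respectively, $X>0$ and
$$X+\varepsilon(\ell^2-1)(1+\xi)-\frac{4\ell^2}X\ge0\qquad\text{on }(-\infty,t_a). \tag{3.9}$$
Moreover, (3.6) with $k=\min\{\ell,2\}$ reads
$$R_\ell(\varphi)\ge\int_{-\infty}^0Xg^2\varphi^2\,dt+\kappa\int_Ts^2\varphi^2\,dt,$$
and the same holds for $\chi$.

Next we estimate $Q_\ell(\chi)$. By (2.5), $b_1(t_a)=-\cos a$. We integrate $(\chi_t-b_1\chi)^2\ge0$ over the cap, and $(\chi_t+c\chi)^2\ge0$ over $[t_a,0]$. This gives
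$$\int_{-\infty}^{t_a}\big(\chi_t^2+(1-\lambda s^2)\chi^2\big)dt\ge-\chi(t_a)^2\cos a,\qquad\int_{t_a}^0(\chi_t^2+\chi^2)\,dt\ge\chi(t_a)^2\cos a .$$
The boundary terms cancel upon addition, and so
$$Q_\ell(\chi)\ge(\ell^2-1)\int_{-\infty}^0\chi^2\,dt-\int_{t_a}^0\lambda s^2\chi^2\,dt .$$

Finally, $X\varphi^2-4\ell|\varphi\chi|\ge-4\ell^2\chi^2/X$. The difference of the two sides of (3.7) is therefore at least
$$\int_{-\infty}^{t_a}\Big[X+\varepsilon(\ell^2-1)(1+\xi)-\frac{4\ell^2}X\Big]g^2\chi^2\,dt+\int_{t_a}^0\Big[X-\frac4X-\varepsilon\lambda s^2+(\ell^2-1)\Big(\varepsilon-\frac4X\Big)\Big]\chi^2\,dt .$$
The first bracket is nonnegative by (3.9). The second is nonnegative by (3.8), since $4/X<0.62$ there. ∎

## 4. The Payne–Pólya–Weinberger inequality for arbitrary spherical domains

Without Assumption 3.1 the function $\Psi$ can no longer be folded, and its means over the circles $r=a$ and $r=\pi-a$ may have different phases. Our second main result shows that (3.2) persists apart from a range of indices that is bounded independently of $\Omega$.

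**Theorem 4.1.** *Let $\Omega\subset\mathbb S^2$ be any nonempty open set. Then $\lambda_{m+1}\le\Phi(\lambda_m)$ in each of the following cases.*

1. *$m\in\{2,3\}$, or $m=1$ and $\lambda_1\ge2$.*
2. *$\Omega=-\Omega$ and $\lambda_m\ge12$. The latter condition holds for all $m\ge10$.*
3. *$\lambda_m\ge72$. This holds for all $m\ge65$.*

The statements about indices follow from domain monotonicity, since $\lambda_{10}(\mathbb S^2)=12$ and $\lambda_{65}(\mathbb S^2)=72$.

**Remark 4.2.** For a general set, Theorem 4.1 leaves open the indices $4\le m\le64$ for which $\lambda_m<72$. The threshold $72$ has not been optimised. Our proofs are two-dimensional, and we make no claim about $\mathbb S^n$ for $n\ge3$.

We expect that no exception actually occurs.

**Conjecture 4.3.** *Inequality (3.2) holds for every nonempty open $\Omega\subset\mathbb S^2$ and every $m$ with $\lambda_m\ge2$.*

For part (3) we need to know that a spectral gap allows us to cut off elements of $E_m$ at little cost in energy. Given $\lambda=\lambda_m$, let $D$ be the operator on $E_m$ defined by $Du_k=(\lambda-\lambda_k)u_k$. Then $0\le D\le\lambda$ and $\langle Dh,h\rangle=-q_\lambda(h)$.

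**Lemma 4.4** (Localisation). *Let $\lambda=\lambda_m\ge2$, and suppose that $\lambda_{m+1}\ge\Lambda$. Then for all real $h\in E_m$ and all $\eta\in C^{1,1}(\mathbb S^2)$ with $0\le\eta\le1$,*
$$q_\lambda(\eta h)\le\frac5{12}\langle Dh,h\rangle+\frac{40}3\|h\nabla\eta\|_2^2+\frac{10}\gamma\|h\Delta\eta\|_2^2 .$$

*Proof.* Let $y\in H^1_0(\Omega)$ be the component of $\eta h$ orthogonal to $E_m$. Since $q_\lambda\le0$ on $E_m$, we have $q_\lambda(\eta h)\le q_\lambda(y)$. By the hypothesis and (2.2),
$$\|y\|_2^2\le\frac{q_\lambda(y)}\gamma,\qquad\|\nabla y\|_2^2=q_\lambda(y)+\lambda\|y\|_2^2\le\frac53\,q_\lambda(y).$$
Writing $q_\lambda(\cdot,\cdot)$ for the associated bilinear form and integrating by parts, we get
$$q_\lambda(y)=q_\lambda(\eta h,y)=-\langle Dh,\eta y\rangle+\int\big(2h\nabla\eta\cdot\nabla y+hy\,\Delta\eta\big).$$
As $y\perp Dh$, we may replace $\eta$ by $\eta-\frac12$ in the first term on the right. Using $\|Dh\|_2^2\le\lambda\langle Dh,h\rangle$ and $\lambda/\gamma\le\frac23$, we arrive at
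$$q_\lambda(y)^{1/2}\le\big(\tfrac16\langle Dh,h\rangle\big)^{1/2}+\big(\tfrac{20}3\big)^{1/2}\|h\nabla\eta\|_2+\gamma^{-1/2}\|h\Delta\eta\|_2 .$$
It remains to apply $(x_1+x_2+x_3)^2\le\frac52x_1^2+2x_2^2+10x_3^2$. ∎

*Proof of Theorem 4.1.* Part (1) is contained in Lemma 3.6. For the other two parts, put $\lambda=\lambda_m$ and suppose for a contradiction that $\lambda_{m+1}>\Lambda$. Take $z$ and $\Psi$ from Lemma 3.4. By (3.3), it suffices to show that $q_\Lambda(G\Psi)\le0$.

(2) Since $\lambda_{m+1}>\lambda_m$, the space $E_m$ is invariant under the antipodal map. As $G$ is odd, so is the subspace $\{\Psi\in E_m:G\Psi\perp E_m\}$. We may thus take $\Psi$ to be even or odd, and with real mean over $r=a$. Then $q^N_\Lambda(G\Psi)$, $q^N_\lambda(\Psi)$ and $q_\lambda^N(\operatorname{Im}\Psi)$ are each one half of the corresponding form on $\mathbb S^2$. Lemma 3.7 gives $q_\Lambda(G\Psi)\le0$.

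(3) Let $\beta=\beta(r)$ satisfy $\beta(0)=0$, where $\beta'$ is continuous, vanishes outside $[\frac\pi6,\frac{5\pi}6]$, equals $1$ on $[\frac\pi3,\frac{2\pi}3]$, and is affine on the two intervals in between. Then $\beta$ increases from $0$ to $\frac\pi2$. We have $|\beta''|\le6/\pi$ and $|\beta'\cot r|\le1$, so $|\Delta\beta|\le3$. The functions $\eta_+=\cos\beta$ and $\eta_-=\sin\beta$ therefore satisfy
$$\sum_\pm\eta_\pm^2=1,\qquad\sum_\pm|\nabla\eta_\pm|^2=\beta'^2\le\mathbf 1_T,\qquad\sum_\pm(\Delta\eta_\pm)^2=\beta'^4+(\Delta\beta)^2\le10\cdot\mathbf 1_T. \tag{4.1}$$

Choose unimodular constants $\zeta_\pm$ such that $\zeta_+\Psi$ has real mean over $r=a$ and $\zeta_-\Psi$ has real mean over $r=\pi-a$. Put $h_\pm=\operatorname{Im}(\zeta_\pm\Psi)\in E_m$.

Since $a<\pi/6$, each $\eta_\pm$ equals $1$ on its own circle and $0$ on the other one. Hence Lemma 3.7 applies to $\zeta_\pm\eta_\pm\Psi$ on both hemispheres, and yields
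$$q_\Lambda(\eta_\pm G\Psi)\le q_\lambda(\eta_\pm\Psi)+\varepsilon\,q_\lambda(\eta_\pm h_\pm)-\kappa\int_T\eta_\pm^2|\Psi|^2 .$$
We add these two inequalities and use the IMS localisation formula [7],
$$\sum_\pm q_\mu(\eta_\pm F)=q_\mu(F)+\int\beta'^2|F|^2 .$$
Since $|G|=1$ on $T$, the error terms on the two sides cancel, and we are left with
$$q_\Lambda(G\Psi)\le-\langle D\Psi,\Psi\rangle+\varepsilon\sum_\pm q_\lambda(\eta_\pm h_\pm)-\kappa\int_T|\Psi|^2 .$$

Now $|h_\pm|\le|\Psi|$, and $\langle Dh_\pm,h_\pm\rangle\le\langle D\Psi,\Psi\rangle$ because $D$ is real and nonnegative. By Lemma 4.4 and (4.1),
$$\varepsilon\sum_\pm q_\lambda(\eta_\pm h_\pm)\le\langle D\Psi,\Psi\rangle+\Big(16+\frac{120}\gamma\Big)\int_T|\Psi|^2 .$$
For $\lambda\ge72$ we have $\gamma\ge108$, so $16+120/\gamma<17.2<17.4\le\kappa$. Hence $q_\Lambda(G\Psi)\le0$. ∎

## Appendix A. A monotonicity estimate for the eigenfunctions of a cap

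This appendix supplies (3.9) for $\ell=1$. We use the notation of Section 2. The inequality $\sigma\tau\ge1$ below is a quantitative form of the monotonicity of $g$ proved in [4]; it is an equality on the hemisphere.

**Proposition A.1.** *Let $\lambda\ge2$. On $(-\infty,t_a)$ we have*
$$0<\tau\le p+1-\frac{\lambda s^2}4\qquad\text{and}\qquad\sigma\tau\ge1 .$$

*Proof.* Put $F=\psi/U$, so that $\tau=F_t/F$. Then $(U^2F_t)_t=U^2F>0$, and $U^2F_t\to0$ as $t\to-\infty$. Hence $\tau>0$, and
$$\tau_t=1-\tau^2+2p\tau. \tag{A.1}$$

Set $E=2c-\lambda s^2/p$ and $M=(\lambda-2)s^2\ge0$. By (2.5),
$$\tau=p+c-E,\qquad E_t=M-2cE+E^2 .$$
As $t\to-\infty$ we have $p=\frac12\lambda s^2+O(s^4)$, so $E=O(s^2)$ and $\tau=1+O(s^2)$. Since
$$(s^2E)_t=s^2(M+E^2)\ge\tfrac14(\lambda-2)(s^4)_t,$$
we get $E\ge M/4\geq0$. Together with $c+\frac12s^2\le1$, this gives the upper bound on $\tau$.

We next show that $\rho:=s^2\tau/p$ is nondecreasing. By (2.5) and (A.1),
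$$\frac{\rho_t}\rho=\frac1\tau-c+2E=:Z .$$
Let $W=M-3cE+E^2$. Direct differentiation gives
$$W_t=(2E-c)W+3E,\qquad Z_t=\Big(c-\frac1\tau\Big)Z+2W .$$
Both $W$ and $Z$ are $O(s^2)$ at $-\infty$. In the first equation the integrating factor $s\exp(-2\int_{-\infty}^t E)$ is bounded near $-\infty$, so $W\ge0$. In the second the coefficient $c-1/\tau$ is integrable near $-\infty$, so $Z\ge0$.

Finally, consider
$$H=(U^2g_t)(U^2F_t)-U^4gF=U^4gF\,(\sigma\tau-1).$$
This function tends to $0$ at both ends of $(-\infty,t_a)$. By (2.4),
$$H_t=U^4gF\,(4p-\gamma s^2\tau)=U^4gFp\,(4-\gamma\rho).$$
Since $\rho$ is nondecreasing, $H$ is first nondecreasing and then nonincreasing. Thus $H\ge0$. ∎

## Appendix B. An estimate for the higher angular modes

Here we prove (3.9) for $\ell\ge2$. Recall that $b_2=2-\lambda s^2/4$ and $\varepsilon=1.2$.

**Proposition B.1.** *Let $\lambda\ge12$, let $\ell\ge2$ be an integer, and put $X=2\sigma(p+b_2)+(\ell^2-4)\xi$. On $(-\infty,t_a)$ we have $X>0$ and*
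$$X^2+\varepsilon(\ell^2-1)(1+\xi)X\ge4\ell^2 .$$

*Proof.* Write $d=t_a-t$ and $X_0=2\sigma(p+b_2)$. We first collect bounds on $p$, $\sigma$ and $\xi$.

Since $U$ is concave in $t$ and vanishes at $t_a$, we have
$$p\le\frac1d,\qquad U(t_a-y)\ge\frac yd\,U(t)\quad\text{for }0\le y\le d. \tag{B.1}$$

Put $\mu^2=5.79$. By (2.3) and (2.5), the function $\arctan(\mu/p)$ has $t$-derivative at least $-\mu$, and it vanishes at $t_a$. So $p\ge\mu\cot(\mu d)$ for $d\le\frac14$. We also have $x\cot x\ge1-0.36x^2$ on $(0,1]$, and $b_2\ge0.55$. It follows that
$$(p+b_2)\,d\ge1+d\,(0.55-2.09\,d)\ge1\qquad\text{for }d\le\tfrac14. \tag{B.2}$$

As $s_t\le s$, (2.3) gives $\gamma s^2\ge7.5e^{-2y}$ at the point $t_a-y$. This exceeds $1$ for $y\le\frac13$. We integrate (2.4) from $t$ to $t_a$, and use (B.1), the monotonicity of $g$ and Jensen's inequality. For $d\le\frac13$ we obtain
$$\sigma\ge\int_0^d\big(7.5e^{-2y}-1\big)\frac{y^2}{d^2}\,dy\ge\frac d3\big(7.5e^{-3d/2}-1\big)\ge d\,(2-2.5\,d). \tag{B.3}$$
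The last step holds because $e^{-3d/2}+d\ge\frac23(1+\log\frac32)>\frac{14}{15}$ for all $d$. Integrating once more,
$$\xi\ge-2\log g\ge2d^2-\tfrac53d^3\qquad\text{for }d\le\tfrac13. \tag{B.4}$$

We now distinguish two ranges.

(i) For $d\le\frac14$, the bounds (B.2)–(B.4) give
$$X_0\ge4-5d\ge2.75,\qquad\xi\ge1.5\,d^2 .$$

(ii) For $d\ge\frac14$, we have $\xi\ge0.098$ by (B.4) and the monotonicity of $g$. Moreover, $\sigma\ge\frac14$. For $d\le\frac13$ this follows from (B.3), while for $d\ge\frac13$ Proposition A.1 and (B.1) give $\sigma\ge1/\tau\ge1/(1+p)\ge\frac14$. By Proposition A.1 again, $p+b_2\ge\tau+1$, and therefore
$$X_0\ge2\sigma\tau+2\sigma\ge2.5 .$$

In particular $X>0$. Let $n=\ell^2-4$, so that $n=0$ or $n\ge5$. Substituting $X=X_0+n\xi$ and discarding the terms containing $\xi^2$, we find
$$X^2+1.2(n+3)(1+\xi)X-4(n+4)\ge\big[X_0^2+3.6(1+\xi)X_0-16\big]+n\big[1.2X_0+(3.2X_0+3.6+1.2n)\xi-4\big].$$

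The first bracket is at least $7.56+9.9-16>0$ in range (i), and at least $6.25+9.88-16>0$ in range (ii).

For $n\ge5$, the second bracket is at least $1.2X_0+17.6\,\xi-4$. In range (i) this is at least $0.8-6d+26.4d^2>0$, and in range (ii) it is at least $3+1.72-4>0$. ∎
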